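\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ot}{\widetilde{O}}

\title{The Space Complexity of Fault-Tolerant Distance Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fault-tolerant distance oracle stores an $n$-vertex graph $G$ and, given a set $F$ of at most $f$ of its edges, approximates distances in $G-F$. Khanna, Konrad, and Putterman constructed deterministic oracles with $\Ot(n\sqrt f)$ bits and stretch $O(\log n\log\log n)$. They conjectured that about $n\sqrt f$ bits are necessary, and asked for the optimal tradeoff between space, stretch, and $f$.

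We show that, for every $f$ and every stretch $t\le\mathrm{polylog}(n)$, the optimal space is $n\sqrt f\,(n/\sqrt f)^{\Theta(1/t)}$ up to polylogarithmic factors. The upper bound is deterministic and runs in polynomial time. It gives constant stretch in $n^{1+\varepsilon}\sqrt f$ bits, and stretch $O(1+\log(n/\sqrt f)/\log\log n)$ in $\Ot(n\sqrt f)$ bits, which is optimal. The lower bound is unconditional, holds for randomized oracles, and proves the conjecture up to a polylogarithmic factor.

Against an oblivious adversary we find the exact exponent. Stretch $2k-1$ is achievable with $\Ot\big(n^{1+1/k}+n\sqrt f\,(n/\sqrt f)^{1/(2k-1)}\big)$ bits. This is tight for stretch $3$, $5$, and $9$, and for every odd stretch under the girth conjecture. Our lower bound also shows that computing a $t$-spanner in one pass over a dynamic stream takes $\Omega(n^2/t^2)$ bits.
\end{abstract}

\section{Introduction}

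\subsection{Background}

A $t$-spanner of a graph is a subgraph in which no distance grows by more than a factor $t$. Spanners that keep this guarantee after any $f$ edge failures are well understood \cite{BDPW18,BDR22}, and they need $\Omega(n\min\{f,n\})$ edges whatever the stretch. Khanna, Konrad, and Putterman \cite{KKP26} discovered that a data structure can be much smaller if it need not be a subgraph.

\begin{definition}
An \textbf{$f$-fault-tolerant distance oracle with stretch $t$} is a bit string computed from a graph $G=(V,E)$, together with a query algorithm. Given the string, a set $F\subseteq E$ with $|F|\le f$, and $u,v\in V$, the algorithm must return a number between $\dist_{G-F}(u,v)$ and $t\cdot\dist_{G-F}(u,v)$. A \emph{deterministic} oracle is always correct. An \emph{oblivious} oracle is randomized, and is correct with probability at least $2/3$ for each fixed $G,F,u,v$.
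\end{definition}

The main theorem of \cite{KKP26} is a deterministic oracle with $\Ot(n\sqrt f)$ bits and stretch $O(\log n\log\log n)$, or $O(\log^3n)$ if polynomial time is required. For $n\le f\le n^{3/2}$ they also obtain stretch $7$ with $\Ot(n^{3/2}f^{1/3})$ bits. They conjecture that polylogarithmic stretch requires $\Omega(n\sqrt f)$ bits.

Parter and Tzalik \cite{PT26} then showed that \emph{connectivity} is cheaper. It can be decided deterministically with $\Ot(n\min\{f^{2/5},n^{3/4}\})$ bits, and it needs $\widetilde\Omega(nf^{1/4})$ bits. For distances they gave fast queries with polylogarithmic stretch in $n^{1+o(1)}\sqrt f$ bits, and asked whether subquadratic space is possible when $f$ is unrestricted. These works leave the following question open.
\begin{center}
\emph{How many bits are needed to achieve stretch $t$ under $f$ edge faults?}
\end{center}

\subsection{Our Contributions}

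Throughout, $1\le f\le\binom n2$.

\paragraph{Deterministic Distance Oracles}

\begin{theorem}[Deterministic oracles]\label{thm:det}
For every integer $2\le k\le n$ there is a deterministic $f$-fault-tolerant distance oracle with stretch $4k-1$ that uses
\[
O\Big(k^4\,n\sqrt f\,\big(n/\sqrt f\big)^{3/(2k+1)}\log^2n\Big)
\]
bits. It is constructed and queried in polynomial time.
\end{theorem}

For stretch $7$ this is $\Ot(n^{8/5}f^{1/5})$ bits. That improves on \cite{KKP26} throughout their range, and it stays subquadratic for all $f\le n^{2-\varepsilon}$.

\paragraph{Lower Bounds}
Erd\H{o}s's girth conjecture for $k$ asserts that there are $N$-vertex graphs with $\Omega(N^{1+1/k})$ edges and girth greater than $2k$. It is known for $k=1,2,3,5$ (see \cite{Ben66,TZ05}).

\begin{theorem}[Lower bounds]\label{thm:lb}
Let $k\ge1$ be an integer. Every $f$-fault-tolerant distance oracle with stretch less than $2k+1$, even an oblivious one, uses in the worst case
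\begin{enumerate}
\item[(a)] $\Omega(n\sqrt f/k^2)$ bits;
\item[(b)] $\Omega\big(k^{-6}\,n\sqrt f\,(n/\sqrt f)^{1/(4k-3)}\big)$ bits;
\item[(c)] $\Omega_k\big(n^{1+1/k}+n\sqrt f\,(n/\sqrt f)^{1/(2k-1)}\big)$ bits, if the girth conjecture holds for $k$.
\end{enumerate}
\end{theorem}

Part (a) proves the conjecture of \cite{KKP26} up to a polylogarithmic factor. It also answers the question of \cite{PT26}: with polylogarithmic stretch and unrestricted $f$, one needs $\widetilde\Omega(n^2)$ bits. Part (b) shows that Theorem~\ref{thm:det} is optimal up to a constant factor in the stretch.

\begin{corollary}[The tradeoff]\label{cor:tradeoff}
For $1\le t\le\mathrm{polylog}(n)$, the optimal space of a deterministic oracle with stretch $t$ is between
\[
\widetilde\Omega\big(n\sqrt f\,(n/\sqrt f)^{1/(2t)}\big)\quad\text{and}\quad\Ot\big(n\sqrt f\,(n/\sqrt f)^{7/t}\big).
\]
The best stretch achievable with $\Ot(n\sqrt f)$ bits is $\Theta\big(1+\log(n/\sqrt f)/\log\log n\big)$.
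\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:lb}(b) with $k=\lfloor(t+1)/2\rfloor$ and Theorem~\ref{thm:det} with $k=\lfloor(t+1)/4\rfloor$. For $t<7$, store the whole graph. The last statement follows because $(n/\sqrt f)^{1/t}$ is polylogarithmic exactly when $t=\Omega(\log(n/\sqrt f)/\log\log n)$.
\end{proof}

\paragraph{Fault-Tolerant Oblivious Spanners}
For oblivious faults we match Theorem~\ref{thm:lb}(c) with no loss in the stretch, and we recover an actual spanner.

\begin{theorem}[Oblivious sketches]\label{thm:obl}
For every integer $k\ge1$ there is a randomized sketch of
\[
\Ot\Big(n^{1+1/k}+n\sqrt f\,\big(n/\sqrt f\big)^{1/(2k-1)}\Big)
\]
bits from which, for each fixed $F\subseteq E$ with $|F|\le f$, a $(2k-1)$-spanner of $G-F$ can be recovered with probability $1-1/\mathrm{poly}(n)$.
\end{theorem}

For example, the oblivious space complexity of stretch $3$ is $\widetilde\Theta(n^{3/2}+n^{4/3}f^{1/3})$. The sketch of \cite{KKP26} has size $\Ot(n\sqrt f)$ and stretch $O(\log n\log\log n)$.

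\paragraph{Distances in Streams of Edges}
The memory of a streaming algorithm that has read the edges of $G$ is an oblivious oracle: to answer a query, continue the stream by deleting $F$. So Theorem~\ref{thm:lb}(a) has the following consequence.

\begin{corollary}[Dynamic streams]
A randomized one-pass algorithm that computes a $t$-spanner of a stream with at most $f$ deletions needs $\Omega(n\sqrt f/t^2)$ bits. With unrestricted deletions it needs $\Omega(n^2/t^2)$ bits.
\end{corollary}

Filtser, Kapralov, and Nouri \cite{FKN21} achieve $\Ot(n^2/t^{3/2})$ bits for $t\le n^{2/3}$, so the complexity is $n^{2-o(1)}$ for every $t=n^{o(1)}$. To our knowledge, earlier polynomial lower bounds for large stretch applied only to restricted families of linear sketches \cite{AKY22,CKL22}.

\paragraph{Comparison with Prior Works}
Both upper bounds use the central mechanism of \cite{KKP26}: a vertex either retains many neighbors in a well-connected set, or its remaining neighbors there are found by sparse recovery. In \cite{KKP26} these sets are expanders, whose robustness was also studied in \cite{BHP24}, or $2$-hop stars. We construct them from weighted walks. Our heavy and critical walks adapt a device from the extremal theory of subdivisions \cite{CJL21,Jan21}, and Claim~\ref{clm:drc} is an instance of dependent random choice \cite{FS11}. Clustering around random centers is standard for spanners \cite{TZ05,BS07}.

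In the lower bounds, layered dense graphs were proposed as hard instances in \cite{FKN21} and analyzed in \cite{AKY22,CKL22}. Splitting the graph into blocks of size $\sqrt f$ is suggested in \cite{KKP26}, and blow-ups of high-girth graphs come from \cite{BDPW18}. The submodular function we use is familiar from multiple-access channels \cite{TH98}. The main new step is Lemma~\ref{lem:chain}.

\subsection{Technical Overview}

\paragraph{Robust Blocks}
Consider random walks from a vertex $c$ in a graph of degree about $d$. Within $k$ steps, the number of likely endpoints must stop growing by a factor $\Delta\approx(n/d)^{1/(k-1)}$ per step. At the first such step, two useful things happen. The last two layers span a subgraph of degree about $d/\Delta$. Also, the walks from $c$ to a typical endpoint are spread over many edges, so few endpoints can be cut off. The adversary can still isolate $c$ itself. We therefore pass to a subset of the endpoints that are joined to one another through many different neighbors of $c$.

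\paragraph{Oblivious Faults}
With random centers, few of the stored walks fail, and no such subset is needed. If the growth stops before the last step, there is enough slack in the stretch to attach both ends of an edge to a center. Otherwise walks spread so widely that about $\Delta$ centers serve the whole graph.

\paragraph{Lower Bounds}
Store a random graph, and let $r(P)$ be the entropy of the oracle given the status of all edges outside $P$. This function is submodular. If the endpoints of $e$ are far apart in $P$, the oracle reveals whether $e$ is present, so $e$ has large marginal value over $P$. We build a layered graph $P$ outward from a vertex $u$, and track the marginal value of an edge from $u$ to a fresh vertex beyond the last layer. It starts at zero. A telescoping argument shows that each layer raises it only slightly, unless the oracle is large.

\subsection{Open Questions}

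\begin{enumerate}
\item \textbf{The Deterministic Exponent.} We do not determine the constant in $\Theta(1/t)$ for deterministic oracles. Theorem~\ref{thm:det} needs about six times the stretch at which Theorem~\ref{thm:lb}(c) gives the same space. Can Theorem~\ref{thm:obl} be matched deterministically?
\item \textbf{Polynomial Stretch.} For unrestricted $f$, where between $n^2/t^2$ and $n^2/t^{3/2}$ does the oblivious complexity lie?
\end{enumerate}

\section{Preliminaries}

\subsection{Notation}

Graphs are simple, undirected, and unweighted, and logarithms are base $2$. We identify a subgraph with its edge set. We write $N_G(u)$ for the neighborhood of $u$, and $[k]=\{1,\dots,k\}$.

\subsection{Sketching Basics}

\begin{fact}\label{fact:sparse}
For $\sigma\ge1$, a set $S\subseteq[n]$ has a deterministic sketch of $O(\sigma\log n)$ bits that can be updated when a given element of $S$ is removed. The sketch reveals $|S|$, and it reveals $S$ if $|S|\le\sigma$. All operations take polynomial time.
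\end{fact}

Indeed, store $|S|$ and the first $\min\{\lfloor\sigma\rfloor,n\}$ power sums of $S$ modulo a prime in $(n,2n]$. Newton's identities recover the polynomial whose roots are $S$.

The \emph{sketch of $u$ into $S$ with capacity $\sigma$} is this sketch of $N_G(u)\cap S$. Since $F\subseteq E$, a query algorithm that knows $S$ can turn it into a sketch of $N_{G-F}(u)\cap S$. It then either recovers all surviving edges from $u$ to $S$, or learns that there are more than $\sigma$ of them. In the second case we say that the sketch \emph{overflows}.

\begin{fact}[$\ell_0$-samplers \cite{JST11}]\label{fact:l0}
A set $S\subseteq[n]$ has a randomized linear sketch of $\mathrm{polylog}(n)$ bits that, except with probability $1/\mathrm{poly}(n)$, returns a uniformly random element of $S$ if $S\neq\emptyset$.
\end{fact}

\subsection{Heavy and Light Walks}\label{sec:walks}

Let $H$ have $m$ edges and no isolated vertices. For $j\ge1$, the \emph{weight} of a $j$-walk $W=(w_0,\dots,w_j)$ is
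\[
\omega(W)=\prod_{i=1}^{j-1}\frac1{\deg_H(w_i)}.
\]
This is $2m$ times its probability under the stationary random walk. Concatenating two walks at a vertex $z$ multiplies their weights and divides by $\deg_H(z)$. Hence the $j$-walks that contain a given walk $W'$ in a given position have total weight $\omega(W')$. In particular, all $j$-walks have total weight $2m$, those starting at $x$ have weight $\deg_H(x)$, and those using an edge of $F$ have weight at most $2j|F|$.

Let $\omega_j(x,y)=\omega_j(y,x)$ be the total weight of the $j$-walks from $x$ to $y$. Given a parameter $\Delta\ge1$, put
\[
T_j=\Delta^{1-j}.
\]
The pair $(x,y)$ is \emph{$j$-heavy} if $\omega_j(x,y)>T_j$, and \emph{$j$-light} otherwise. A $j$-walk is heavy or light according to its pair of endpoints. Every $1$-walk is light. At most $\deg_H(x)/T_j$ vertices form a $j$-heavy pair with $x$.

\section{Robust Blocks in Dense Graphs}\label{sec:blocks}

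\begin{definition}
A pair $(A,A')$ of vertex sets, not necessarily disjoint, is a \emph{$(\sigma,h)$-robust block} of $H$ if the following holds. For every $F\subseteq E(H)$ with $|F|\le f$, there is a set $B$ of at most $\sigma$ vertices such that $\dist_{H-F}(x,x')\le h$ for all $x\in A\setminus B$ and $x'\in A'\setminus B$.
\end{definition}

\begin{lemma}\label{lem:block}
Let $k\ge2$ and $\Delta,d\ge1$ be integers, and let $H$ be a graph on $N$ vertices with all degrees in $[d,2d]$. Suppose that
\[
\Delta^{k-1}\ge 2N/d\qquad\text{and}\qquad d\ge2^{11}k^4\Delta^{3/2}\sqrt f.
\]
Then one can find in polynomial time a $(2\sqrt{f\Delta},\,4k-3)$-robust block $(A,A')$ with $A\ne\emptyset$ and with at least $d(|A|+|A'|)/(800k^4\Delta)$ edges between $A$ and $A'$.
\end{lemma}

For the proof, set
\[
\eta=k^{-2},\qquad K=\frac d\Delta,\qquad \tau=\frac{\eta^2K}{512\Delta},\qquad \kappa=\frac{\eta^2K}{200}.
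\]
The lower bound on $d$ gives
\begin{equation}\label{eq:params}
\frac{8f}\tau\le2\sqrt{f\Delta}<\frac\kappa2\qquad\text{and}\qquad\frac{2kf}K\le\frac\tau4 .
\end{equation}
Call a walk \emph{critical} if it is heavy but all its proper prefixes and suffixes are light.

\begin{claim}\label{clm:critical}
There are a vertex $c$ and a length $2\le j\le k$ such that the critical $j$-walks starting at $c$ have total weight at least $\eta d$.
\end{claim}

\begin{proof}
The light $k$-walks have weight at most $N^2T_k\le Nd/2\le m$, so the heavy ones have weight at least $m$. A shortest heavy subwalk of a heavy walk is critical, and it occupies one of $\binom k2$ intervals of length at least $2$. So for some $j$ the critical $j$-walks have weight at least $m/\binom k2\ge\eta\sum_c\deg(c)$. Average over $c$.
\end{proof}

Fix such $c$ and $j$, and write $T=T_j\le1$ and $\alpha=T/K=T_{j-1}/d$. From now on, ``critical walk'' means a critical $j$-walk starting at $c$. Let $a(z,x)$ be the weight of the critical walks with second vertex $z$ and last vertex $x$, and let $a(x)=\sum_za(z,x)$.

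Prefixes and suffixes of critical walks are light. This gives three bounds on the critical walks ending at a fixed vertex $x$.
\begin{enumerate}
\item[(i)] Those with a given first edge have weight $a(z,x)\le T_{j-1}/d=\alpha$.
\item[(ii)] Those with a given last edge have weight at most $\alpha$.
\item[(iii)] For $1\le i\le j-2$, those with a given directed edge $(w_i,w_{i+1})$ have weight at most $T_iT_{j-1-i}/d^2=\alpha/K$.
\end{enumerate}
Let $L=\{x:a(x)\ge\eta T/4\}$. At most $2d/T$ vertices have $a(x)>0$, so
\begin{equation}\label{eq:L}
|L|\le2d/T\qquad\text{and}\qquad\sum_{x\in L}a(x)\ge\eta d/2.
\end{equation}
Call $x,y\in L$ \emph{linked} if $\sum_za(z,x)a(z,y)\ge\tau\alpha^2$.

\begin{claim}\label{clm:linked}
Let $|F|\le f$, and let $B$ be the set of vertices incident to at least $\tau/4$ edges of $F$. Then $|B|\le2\sqrt{f\Delta}$, and any linked $x,y\notin B$ satisfy $\dist_{H-F}(x,y)\le2k-2$.
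\end{claim}

\begin{proof}
We have $|B|\le8f/\tau$, so the first statement follows from \eqref{eq:params}. Call a critical walk \emph{broken} if it uses an edge of $F$ after its first step. By (ii), (iii), and \eqref{eq:params}, the broken walks ending at $x$ have weight less than $\alpha\tau/4+2kf\alpha/K\le\alpha\tau/2$. The same holds for $y$. On the other hand, (i) gives
\[
\sum_z\min\{a(z,x),a(z,y)\}\ge\frac1\alpha\sum_za(z,x)a(z,y)\ge\alpha\tau.
\]
So some $z$ is the second vertex of both an unbroken walk to $x$ and an unbroken walk to $y$. Dropping their first edges joins $x$ to $y$ in $2(j-1)$ steps.
\end{proof}

\begin{claim}\label{clm:drc}
There is a set $A\subseteq L$ with $|A|\ge\eta/(12\alpha)$ such that for all $x,y\in A$, at least $\eta/(12\alpha)$ vertices are linked to both $x$ and $y$.
\end{claim}

\begin{proof}
For $z\in N_H(c)$, let $\mu(z)=\sum_{x\in L}a(z,x)$. Let $\beta(z)$ be the sum of $a(z,x)a(z,y)$ over the ordered pairs $(x,y)\in L^2$ that are not linked. By \eqref{eq:L} and Cauchy--Schwarz,
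\[
\sum_z\mu(z)^2\ge\frac{\eta^2d}8,\qquad\sum_z\beta(z)\le\tau\alpha^2|L|^2\le\frac{\eta^2d}{128}.
\]
Since $|N_H(c)|\le2d$, some $z_0$ satisfies $\mu(z_0)^2-8\beta(z_0)\ge\eta^2/32$. In particular $\mu(z_0)\ge\eta/6$.

Consider the distribution $\nu(x)=a(z_0,x)/\mu(z_0)$ on $L$. Two independent samples from $\nu$ fail to be linked with probability at most $1/8$. Let $A$ consist of the $x\in L$ that are linked to a set of $\nu$-measure at least $3/4$. By Markov's inequality, $\nu(A)\ge1/2$. Any $x,y\in A$ are both linked to a common set of measure at least $1/2$. Finally, $\nu(x)\le6\alpha/\eta$ for all $x$ by (i), so a set of measure $1/2$ has at least $\eta/(12\alpha)$ elements.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
Take $A$ from Claim~\ref{clm:drc}, and let $A'$ be the set of vertices with at least $\kappa$ neighbors in $A$.

\emph{Robustness.} Given $F$, take $B$ from Claim~\ref{clm:linked}. By \eqref{eq:params}, $|B|<\kappa/2<\eta/(12\alpha)$. So any two vertices of $A\setminus B$ are linked to a common vertex outside $B$, and are within distance $4k-4$ in $H-F$. A vertex of $A'\setminus B$ loses fewer than $\tau/4<\kappa/2$ edges, so it retains a neighbor in $A\setminus B$. This gives the bound $4k-3$.

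\emph{Density.} The critical walks ending in $A$ have weight
\[
S\ge|A|\eta T/4\ge\eta^2K/48\ge4\kappa.
\]
Those whose penultimate vertex lies outside $A'$ have weight at most $\sum_w\omega_{j-1}(c,w)\kappa/d\le2\kappa\le S/2$. By (ii), the number of adjacent pairs in $A'\times A$ is therefore at least $S/(2\alpha)\ge|A|\eta K/8\ge\kappa|A|$. By the definition of $A'$, it is also at least $\kappa|A'|$. An edge accounts for at most two pairs, so there are at least $\kappa(|A|+|A'|)/4$ edges, as claimed.

\emph{Running time.} Fix $j$ and a $j$-heavy pair $(c,x)$. A $j$-walk from $c$ to $x$ is critical exactly when, for $0<i<j$, the pair $(c,w_i)$ is $i$-light and $(w_i,x)$ is $(j-i)$-light. These conditions restrict each position separately, so $a(z,x)$ can be computed by dynamic programming. It then suffices to try all $c$, $j$, and $z_0$.
\end{proof}

\section{Deterministic Fault-Tolerant Distance Oracles}

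We now prove Theorem~\ref{thm:det}. Set
\[
\Delta=\big\lceil(n/\sqrt f)^{2/(2k+1)}\big\rceil,\qquad\sigma=2\sqrt{f\Delta},\qquad d_0=\big\lceil2^{11}k^4\Delta^{3/2}\sqrt f\,\big\rceil.
\]

\subsection{Constructing the Data Structure}

Start with $R=E$, and repeat the following while $|R|\ge nd_0$.
\begin{enumerate}
\item Let $d=\lfloor|R|/n\rfloor$. Repeatedly discard vertices of degree less than $d$ from a copy of $R$. This leaves a nonempty subgraph of minimum degree at least $d$.
\item Split each vertex of this subgraph into copies, dividing its edges so that each copy has degree in $[d,2d]$. Call the result $H$.
\item Apply Lemma~\ref{lem:block} to $H$, and let $(A,A')$ be the image of the block in $V$.
\item Store $A$ and $A'$. Store the sketch of every vertex of $A$ into $A'$ and of every vertex of $A'$ into $A$, with capacity $\sigma$. These sketches use \emph{all} edges of $G$.
\item Remove from $R$ all edges between $A$ and $A'$.
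\end{enumerate}
Finally, store the remaining set $R$.

The lemma applies in step 3, because $H$ has $N\le2|R|/d\le4n$ vertices and
\[
2N/d\le8n/d_0\le n/(\Delta^{3/2}\sqrt f)\le\Delta^{k-1}.
\]
Distinct edges of $H$ correspond to distinct edges of $G$, and walks of $H$ project to walks of $G$. So $(A,A')$ is a $(\sigma,4k-3)$-robust block of $G$: lift $F$ to $H$, and project the set $B$ back to $V$. Projection does not increase $|A|$ or $|A'|$.

\subsection{Bounding the Space}

Suppose that an iteration removes $x\geq1$ edges from $R$. Since $d\ge|R|/(2n)$, Lemma~\ref{lem:block} gives
\[
|A|+|A'|\le1600k^4n\Delta\cdot x/|R|.
\]
Over all iterations, the fractions $x/|R|$ sum to at most $\sum_{i\le n^2}1/i=O(\log n)$. Each vertex of a block costs $O(\sigma\log n)$ bits, and the final $R$ costs $O(nd_0\log n)$ bits. The total is $O(k^4n\Delta^{3/2}\sqrt f\log^2n)$, which is the bound in Theorem~\ref{thm:det}.

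\subsection{Reporting Distances}

Given $F$, update all the sketches and form a graph $G^*$ on $V$. It contains $R\setminus F$ and all edges recovered from sketches. For each block $(A,A')$, it also joins every $x\in A$ whose sketch into $A'$ overflows to every $x'\in A'$ whose sketch into $A$ overflows. Return $(4k-1)\cdot\dist_{G^*}(u,v)$.

\begin{claim}
We have $G-F\subseteq G^*$, and the endpoints of each edge of $G^*$ are within distance $4k-1$ in $G-F$.
\end{claim}

\begin{proof}
An edge of $G-F$ that is not in $R$ runs between the two sides of a block. Either one of its endpoints recovers it, or both sketches overflow and it is added.

For the second statement, consider an added edge $xx'$, and let $B$ be the exceptional set of its block. Since $|B|\le\sigma$ and both sketches overflow, $x$ has a surviving neighbor in $A'\setminus B$ and $x'$ has one in $A\setminus B$. These neighbors are within distance $4k-3$.
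\end{proof}

Hence $\dist_{G^*}\le\dist_{G-F}\le(4k-1)\dist_{G^*}$, which proves Theorem~\ref{thm:det}.

\section{Optimal Spanner Sketches Against an Oblivious Adversary}

We prove Theorem~\ref{thm:obl}. For $k=1$ we store $G$, and increasing $k$ beyond $\log n$ changes the bound only by a constant factor. So assume $2\le k\le\lceil\log n\rceil$. Set
\[
D=\max\big\{n^{1/k},\,(nf^{k-1})^{1/(2k-1)}\big\},\qquad\Delta=(n/D)^{1/(k-1)},\qquad b=D/\Delta .
\]
Then $\Delta\ge1$, $1\le b\le D$, and $f\le bD$. Our target is $\Ot(nD)$ bits. Also set
\[
\rho=\lceil100k\log n\rceil,\qquad\sigma=100k\rho b,\qquad\tau=20kD\log n.
\]

\subsection{Building the Spanner Sketch}

Let $H\subseteq G$ have $m$ edges, and let $c\in V(H)$ and $1\le i\le k$. The \emph{inner cluster} of radius $i$ around $c$ contains each $x$ with $(c,x)$ $i$-light, independently with probability $\omega_i(c,x)/T_i$. The \emph{outer cluster} of radius $i$ contains every $x$ with $(c,x)$ $i$-heavy. For each member $x$ of a cluster, we store one $i$-walk from $c$ to $x$, chosen with probability proportional to its weight. The member is \emph{dead} if this walk meets $F$, and \emph{live} otherwise.

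A given $i$-walk $W$ from $c$ is stored with probability at most $\omega(W)/T_i$. Equality holds for light walks in an inner cluster. So if each vertex is a center with probability $p$, then the clusters of either type satisfy
\begin{equation}\label{eq:clusters}
\E[\text{total size}]\le2mp/T_i,\qquad\E[\text{number of dead members}]\le2kfp/T_i.
\end{equation}

Start with $R=E$. Run $\rho$ rounds, stopping early if $|R|\le2nD$. In each round let $d=|R|/(2n)>D$, and obtain $H$ from $R$ by repeatedly discarding vertices of degree less than $d$. Then $nd\le m\le2nd$. There are two kinds of round.

\paragraph{Clustered round: the heavy $(k-1)$-walks of $H$ have weight at least $m/4$.}
Consider the shortest heavy prefix of each such walk. It follows that for some $2\le j\le k-1$, the heavy $j$-walks whose prefix of length $j-1$ is light have weight at least $m/(4k)$.

Make each vertex a center independently with probability $p=T_{j-1}/d$. For each center $c$, build the inner cluster $I_c$ of radius $j-1$ and the outer cluster $O_c$ of radius $j$. Store the sketch of each $u\in O_c$ into $I_c$ with capacity $\sigma$, and of each $v\in I_c$ into $O_c$ with capacity $\sigma\Delta$. Call an edge of $G$ \emph{covered} if it joins some $I_c$ to the corresponding $O_c$. Remove the covered edges from $R$.

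\paragraph{Expanding round: the heavy $(k-1)$-walks of $H$ have weight less than $m/4$.}
Call a directed edge \emph{spreading} if the light $(k-1)$-walks that begin with it have weight at least $1/2$. Fewer than $m/2$ directed edges are not spreading. \emph{Mark} every edge of $H$ that is spreading in both directions, and remove these edges, at least $m/2$ of them, from $R$.

Make each vertex a center independently with probability $p=T_{k-1}/D=\Delta/n$. For each center $c$, build the inner cluster $I_c$ of radius $k-1$. Store the sketch of every vertex of $G$ into $I_c$ with capacity $\sigma$.

\paragraph{After the last round.}
Store $R$, and attach $O(\log n)$ independent $\ell_0$-samplers to each sketch above. Let $M$ be the set of edges of $G$ that are neither covered nor in $R$. Every edge of $M$ was marked in some round. For each vertex, store a sketch of its neighborhood in $M$ with capacity $\rho\tau$. The stored data determines whether a failed edge belongs to $M$, so these sketches can also be updated.

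\subsection{Bounding the Space}

\begin{claim}
The expected size of the sketch is $\Ot(nD)$ bits.
\end{claim}

\begin{proof}
We first show that each round removes at least $|R|/(32k)$ edges in expectation. This is clear for an expanding round. In a clustered round, fix a directed edge $(v,u)$ of $H$. Let $C$ be the set of $c$ for which $(c,v)$ is $(j-1)$-light and $(c,u)$ is $j$-heavy, and let
\[
\pi(v,u)=\sum_{c\in C}\omega_{j-1}(c,v)/\deg_H(v)\le1.
\]
By the choice of $j$, these numbers sum to at least $m/(4k)$. Each $c\in C$ independently becomes a center with $v\in I_c$ and $u\in O_c$, with probability $\omega_{j-1}(c,v)/d$. So $vu$ is covered with probability at least $1-e^{-\pi(v,u)}\ge\pi(v,u)/2$. In expectation, at least $m/(16k)\ge|R|/(32k)$ edges are therefore covered. The final $R$ has expected size at most $2nD+n^2(1-\frac1{32k})^\rho\le2nD+1$.

By \eqref{eq:clusters}, a clustered round has $\E\sum_c|I_c|\le4n$ and $\E\sum_c|O_c|\le4n\Delta$. An expanding round has at most $\Delta$ centers in expectation. In both cases the expected cost is $\Ot(n\Delta\sigma)=\Ot(nD)$. The sketches for $M$ cost $\Ot(n\tau)=\Ot(nD)$.
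\end{proof}

\subsection{Proving Spanner Recovery}

Fix $F$. Let $G^*$ consist of $R\setminus F$, the stored walks that avoid $F$, and all edges obtained from the updated sketches and samplers. Unless a sampler fails, $G^*\subseteq G-F$.

\begin{claim}\label{clm:good}
With probability at least $4/5$, both of the following hold.
\begin{enumerate}
\item If the sketch of $u$ into a cluster overflows, then $G^*$ joins $u$ to a live member of that cluster.
\item If at least $\tau$ edges at $v$ that were marked in one round survive, then $v$ is a live member of a cluster of that round.
\end{enumerate}
\end{claim}

\begin{proof}
By \eqref{eq:clusters} and $f\le bD$, each round has in expectation at most $2kb$ dead members of inner clusters and at most $2kb\Delta$ dead members of outer clusters. By Markov's inequality, with probability at least $23/25$ the totals over all rounds are at most $\sigma/2$ and $\sigma\Delta/2$. Then at least half of the neighbors counted by an overflowing sketch are live, and the samplers find one with high probability.

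For the second statement, condition on the earlier rounds. The light $(k-1)$-walks from $v$ that begin with a surviving marked edge have weight at least $\tau/2$. Those that meet $F$ later have weight at most $2kf/d\le2kD$, since such a walk weighs at most $1/d$ times its tail. So the light $(k-1)$-walks that end at $v$ and avoid $F$ have weight at least $8kD\log n$.

If those starting at $c$ have weight $y_c$, then $c$ is a center with $v$ as a live member with probability $p\,y_c/T_{k-1}=y_c/D$. These events are independent, so none occurs with probability at most $e^{-8k\log n}$. Take a union bound over vertices and rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obl}]
Assume the events of Claim~\ref{clm:good}, and let $uv$ be an edge of $G-F$ that is not in $G^*$. Then every sketch containing $uv$ overflows.

Suppose $uv$ is covered, say with $v\in I_c$ and $u\in O_c$. In $G^*$, the vertex $u$ is within distance $j$ of $c$, and $v$ is within distance $j+1$. So $\dist_{G^*}(u,v)\le2j+1\le2k-1$.

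Otherwise $uv\in M$, and more than $\rho\tau$ edges of $M$ survive at $v$. At least $\tau$ of them were marked in the same round, so $v$ is a live member of a cluster $I_c$ of radius $k-1$. The sketch of $u$ into $I_c$ overflows, so $u$ is within distance $k$ of $c$. Again $\dist_{G^*}(u,v)\le2k-1$.

Finally, build $O(\log n)$ independent copies, discard any copy whose size exceeds $10$ times the bound on its expectation, and output the union of the graphs $G^*$.
\end{proof}

\section{Lower Bounds}

Fix an oblivious oracle with $s$ bits and stretch $t<2k+1$.

\subsection{From Oracles to Submodular Functions}

Let $U$ be a graph on at most $n$ vertices. Form $G$ by keeping each edge $e\in U$ independently with probability $1/2$, and let $X_e$ indicate that $e$ is kept. Let $\mathcal S$ be the stored string, and let $\xi$ denote all the random bits of the oracle. For $P,Y\subseteq U$, use Shannon entropy to define
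\[
r(P)=\mathsf H(\mathcal S\mid X_{U\setminus P},\xi),\qquad r(Y\mid P)=r(Y\cup P)-r(P).
\]
Then $r(\emptyset)=0$ and $r(U)\le s$. For $e\notin P$,
\begin{equation}\label{eq:marginal}
r(e\mid P)=\mathsf I(\mathcal S;X_e\mid X_{U\setminus(P+e)},\xi)=1-\mathsf H(X_e\mid\mathcal S,X_{U\setminus(P+e)},\xi).
\end{equation}
This is nonnegative and does not increase as $P$ grows. So $r$ is monotone and submodular, and $r(Y\mid P)$ is nonincreasing in $P$ for every $Y$. By the chain rule, any sets $Q,Y_1,\dots,Y_\ell$ satisfy
\begin{equation}\label{eq:loo}
\sum_ir\Big(Y_i\ \Big|\ Q\cup\bigcup_{i'\ne i}Y_{i'}\Big)\le r\Big(\bigcup_iY_i\ \Big|\ Q\Big).
\end{equation}

\begin{claim}\label{clm:far}
If $e=uw\in U$, $|U\setminus P|\le f$, and $\dist_P(u,w)\ge2k+1$, then $r(e\mid P)\ge c_0$, where $c_0>0$ is an absolute constant.
\end{claim}

\begin{proof}
The variables $X_{U\setminus(P+e)}$ determine the valid fault set $F=G\setminus(P+e)$. The distance from $u$ to $w$ in $G-F$ is $1$ if $X_e=1$, and at least $2k+1>t$ otherwise. So one query determines $X_e$ with probability at least $2/3$. Apply Fano's inequality in \eqref{eq:marginal}.
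\end{proof}

\subsection{The Layering Lemma}

Give the elements $i$ of a finite set $I$ independent uniform labels $\lambda(i)\in[k]$, and put $I_g=\lambda^{-1}(g)$. If each random variable $\phi_i$ is independent of $\lambda(i)$, then
\begin{equation}\label{eq:plant}
\sum_{i\in I}\E\,\phi_i=k\cdot\E\sum_{i\in I_g}\phi_i\qquad\text{for every }g\in[k].
\end{equation}

Now fix $Q\subseteq U$ and sets $Z_{i,g}\subseteq U$ for $i\in I$ and $0\le g\le k$. In our applications, $Z_{i,g}$ attaches $i$ to the $g$th of a sequence of layers. Write $Z_{J,g}=\bigcup_{i\in J}Z_{i,g}$, and let
\[
P_h=Q\cup\bigcup_{g=1}^h\big(Z_{I_g,g-1}\cup Z_{I_g,g}\big)\qquad(0\le h\le k).
\]
Define $P_h^{-i}$ in the same way, with $i$ omitted from $I$.

\begin{lemma}\label{lem:chain}
For every $h\in[k]$,
\[
\sum_{i\in I}\E\,r\big(Z_{i,0}\mid P_h^{-i}\cup Z_{i,h}\big)\le k\sum_{g=1}^h\E\,r\big(Z_{I_g,0}\mid P_{g-1}\cup Z_{I_g,g}\big).
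\]
\end{lemma}

\begin{proof}
Let $\phi_g(i)=r(Z_{i,0}\mid P_g^{-i}\cup Z_{i,g})$. This does not depend on $\lambda(i)$, and $\phi_0(i)=0$.

Fix the labels and $g\ge1$, and list $I_g=\{i_1,\dots,i_\ell\}$. Put $Y=Z_{I_g,0}$, and define
\[
R_0=P_{g-1}\cup Z_{I_g,g},\qquad R_a=R_{a-1}\cup Z_{i_a,g-1}\quad(1\le a\le\ell).
\]
For $i=i_a$, we have $R_{a-1}\subseteq P_g^{-i}\cup Z_{i,g}$ and $R_a\supseteq P_{g-1}^{-i}\cup Z_{i,g-1}$. Therefore
\[
\phi_g(i)-\phi_{g-1}(i)\le r(Z_{i,0}\mid R_{a-1})-r(Z_{i,0}\mid R_a)\le r(Y\mid R_{a-1})-r(Y\mid R_a).
\]
The second inequality holds because $Z_{i,0}\subseteq Y$, so that $r(Y\mid R)-r(Z_{i,0}\mid R)=r(Y\mid R\cup Z_{i,0})$ is nonincreasing in $R$. Summing over $a$ gives
\[
\sum_{i\in I_g}\big(\phi_g(i)-\phi_{g-1}(i)\big)\le r(Y\mid R_0).
\]
Take expectations, apply \eqref{eq:plant}, and sum over $g\le h$.
\end{proof}

\subsection{The $n\sqrt f$ Lower Bound}

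Write $U(A,B)$ for the set of edges of $U$ between vertex sets $A$ and $B$.

\begin{proof}[Proof of Theorem~\ref{thm:lb}(a)]
Let $b=\min\{\lfloor\sqrt f\rfloor,\lfloor n/2\rfloor\}\ge\sqrt f/3$, and let $U$ consist of $\lfloor n/(2b)\rfloor$ disjoint copies of $K_{b,b}$. Fix one copy, with sides $x$ and $y$, and let $Q=U\setminus U(x,y)$. Give its vertices independent uniform labels in $[k]$. Let $x_g$ and $y_g$ be the vertices of $x$ and $y$ with label $g$.

Fix $u\in x$ and the labels on $x$. Apply Lemma~\ref{lem:chain} with $h=k$ and
\[
I=y,\qquad Z_{w,0}=\{uw\},\qquad Z_{w,g}=U(x_g-u,\,w)\quad(g\ge1).
\]
Within this copy, $P_k^{-w}\cup Z_{w,k}$ joins only consecutive sets in the sequence
\[
\{u\},\ y_1-w,\ x_1-u,\ \dots,\ y_k-w,\ x_k-u,\ \{w\}.
\]
So $u$ and $w$ are at distance at least $2k+1$, and at most $b^2\le f$ edges of $U$ are missing. By Claim~\ref{clm:far}, each term on the left of the lemma is at least $c_0$. Shrinking the conditioning on the right gives
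\[
c_0b\le k\sum_{g=1}^k\E\,r\Big(U(u,y_g)\ \Big|\ Q\cup\bigcup_{h\le g}U(x_h-u,y_h)\Big).
\]
The term for $u$ does not depend on the label of $u$. Sum over $u\in x$, and apply \eqref{eq:plant} and then \eqref{eq:loo}:
\[
c_0b^2\le k^2\sum_{g=1}^k\E\,r\Big(U(x_g,y_g)\ \Big|\ Q\cup\bigcup_{h<g}U(x_h,y_h)\Big)\le k^2\,r\big(U(x,y)\mid Q\big).
\]
The last step is the chain rule. By \eqref{eq:loo}, the quantities $r(U(x,y)\mid Q)$ sum to at most $s$ over all the copies. Hence $s\ge c_0b^2\lfloor n/(2b)\rfloor/k^2=\Omega(n\sqrt f/k^2)$.
\end{proof}

\subsection{The Dependence on the Stretch}

We now let the complete bipartite graphs overlap along a graph of high girth. This requires two nested applications of Lemma~\ref{lem:chain}.

\begin{lemma}\label{lem:blowup}
Let $\Gamma$ be a bipartite graph with girth greater than $2k$ and maximum degree at most $\Delta$. If $b$ is a positive integer with $b|V(\Gamma)|\le n$ and $2b^2\Delta\le f$, then $s\ge c_0b^2|E(\Gamma)|/k^6$.
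\end{lemma}

\begin{proof}
Call the vertices of $\Gamma$ left and right \emph{nodes}. Form $U$ by replacing each node with a set of $b$ vertices and each edge with a complete bipartite graph. We identify a node with its set of vertices.

Give every vertex \emph{and every node} an independent uniform label $\lambda(\cdot)\in[k]$. For a node $z$, let $z_h$ be its set of vertices with label $h$. Let $V_h$ be the union of $z_h$ over all right nodes $z$. For a left node $x$, let $W_{x,h}$ be the union of the left nodes $x'\ne x$ with $\lambda(x')=h$. For $u\in x$, put
\[
x^u_0=B_0=\{u\},\qquad x^u_h=x_h-u,\qquad B_h=x^u_h\cup W_{x,h}\quad(h\ge1).
\]

\emph{Step 1: layering the vertices of a right node.}
Fix a left node $x$, a vertex $u\in x$, and a neighbor $y$ of $x$ in $\Gamma$. Let $Q_y$ consist of all edges of $U$ that avoid $x\cup y$, together with $U(x^u_{\lambda(z)-1}\cup x^u_{\lambda(z)},\,z)$ for each neighbor $z\ne y$ of $x$. Fix all labels except those of the vertices of $y$. Apply Lemma~\ref{lem:chain} at level $k$, with $I=y$, $Q=Q_y$, and $Z_{w,h}=U(B_h,w)$. The graph $P=P_k^{-w}\cup Z_{w,k}$ misses at most $2b^2\Delta\le f$ edges of $U$.

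We claim that $\dist_P(u,w)\ge2k+1$. Give the vertices of $x^u_h$ height $2h$, give each $w'\in y-w$ height $2\lambda(w')-1$, and give $w$ height $2k+1$. An edge of $P$ between $x$ and $y$ changes the height by exactly $1$.

Suppose $P$ has a path from $u$ to $w$ of length at most $2k$. Its length is odd, so its projection to $\Gamma$, together with $xy$, has at most $2k$ edges. By the girth assumption these edges form a tree. Hence whenever the path leaves $x\cup y$ along some edge of $\Gamma$, it returns along the same edge. An excursion from $x$ into a node $z$ starts and ends at heights in $\{2\lambda(z)-2,2\lambda(z)\}$. An excursion from $y$ into a node $x'$ starts and ends at heights in $\{2\lambda(x')-1,2\lambda(x')+1\}$. Each excursion has at least two edges and changes the height by at most $2$. So the path needs $2k+1$ edges to climb from $u$ to $w$, a contradiction.

Claim~\ref{clm:far} and Lemma~\ref{lem:chain} now give
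\begin{equation}\label{eq:step1}
c_0b\le k\sum_{h=1}^k\E\,r\big(U(u,y_h)\mid Q_y\cup U(B_h,y_h)\big).
\end{equation}

\emph{Step 2: layering the neighbors of $x$.}
Fix $x$, $u$, $h$, and all labels except those of the right nodes. Apply Lemma~\ref{lem:chain} at level $h$, with
\[
I=N_\Gamma(x),\qquad Q=Q_{x,h}:=U(W_{x,h},V_h),\qquad Z_{z,g}=U(x^u_g,z_h).
\]
For $y\in I$, we have $P_h^{-y}\cup Z_{y,h}\subseteq Q_y\cup U(B_h,y_h)$. Indeed, the edges of $Q_{x,h}$ that meet $y$ and the edges of $Z_{y,h}$ lie in $U(B_h,y_h)$, and all the others lie in $Q_y$. Let $V_{g,h}$ be the union of $z_h$ over the right nodes with $\lambda(z)=g$. We obtain
\begin{equation}\label{eq:step2}
\sum_{y\in N_\Gamma(x)}\E\,r\big(U(u,y_h)\mid Q_y\cup U(B_h,y_h)\big)\le k\sum_{g=1}^h\E\,r\big(U(u,V_{g,h})\mid Q_{x,h}\cup U(x_g-u,V_{g,h})\big).
\end{equation}

\emph{Step 3: summing.}
Fix $g$ and $h$. Applying \eqref{eq:plant} and \eqref{eq:loo} to the vertices of $x$ gives
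\[
\sum_{u\in x}\E\,r\big(U(u,V_{g,h})\mid Q_{x,h}\cup U(x_g-u,V_{g,h})\big)\le k\,\E\,r\big(U(x,V_h)\mid Q_{x,h}\big).
\]
Applying them to the left nodes gives
\[
\sum_x\E\,r\big(U(x,V_h)\mid Q_{x,h}\big)\le k\,r(U)\le ks.
\]
Now sum \eqref{eq:step1} over all $x$, $u$, and $y$, and use \eqref{eq:step2} and these two bounds. There are at most $k^2$ pairs $(g,h)$, so $c_0b^2|E(\Gamma)|\le k^2\cdot k^2\cdot k^2s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}(b) and (c)]
Suppose that for every $N\ge2$ there is an $N$-vertex graph with girth greater than $2k$ and at least $\varepsilon N^{1+\gamma}$ edges, where $0<\gamma,\varepsilon\le1$. We may take it to be bipartite at the cost of half its edges. We show that
\begin{equation}\label{eq:final}
s=\Omega\Big(\varepsilon k^{-6}\big(n^{1+\gamma}+n\sqrt f\,(n/\sqrt f)^{\gamma/(2-\gamma)}\big)\Big).
\end{equation}
This gives (c) with $\gamma=1/k$. It gives (b) with $\gamma=1/(2k-1)$ and an absolute constant $\varepsilon$, by Erd\H{o}s's standard construction: take a random graph with edge probability $N^{\gamma-1}/4$ and delete one edge from each cycle of length at most $2k$.

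For the first term of \eqref{eq:final}, let $U$ be the bipartite graph on $n$ vertices. Claim~\ref{clm:far} and \eqref{eq:loo} give $s\ge\sum_er(e\mid U-e)\ge c_0|U|$.

For the second term, let $\Delta=(n/\sqrt f)^{2\gamma/(2-\gamma)}\ge1$ and $b_0=\sqrt{f/\Delta}$. Then $(n/b_0)^\gamma=\Delta$, and the second term equals $nb_0\Delta$. If $b_0<8$, this is at most $8nb_0^\gamma\Delta=8n^{1+\gamma}$, and we are done.

Otherwise let $b=\lfloor b_0/8\rfloor$ and $N=\lceil2n/b_0\rceil\le3n/b_0$. Take the bipartite graph on $N$ vertices, and delete edges until at most $N\Delta/2$ remain. Since $N^\gamma\ge\Delta$, this leaves $\Omega(\varepsilon N\Delta)$ edges. Split vertices so that the maximum degree is at most $\lceil\Delta\rceil$. This creates no short cycles and leaves at most $2N$ vertices. We have $2Nb\le n$ and $2b^2\lceil\Delta\rceil\le f$, so Lemma~\ref{lem:blowup} gives $s=\Omega(\varepsilon b^2N\Delta/k^6)=\Omega(\varepsilon nb_0\Delta/k^6)$.
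\end{proof}

\end{document}
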